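# The Exact Fractal Dimension of Eigenvectors of Random Toeplitz Matrices with a Cauchy Component

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical studies indicate that the eigenvectors of random Hermitian Toeplitz matrices are fractal in Fourier space, with information dimension close to $1/2$. We determine this dimension throughout the spectrum for the Gaussian ensemble with an arbitrarily small Cauchy component in its symbol. All but a vanishing fraction of the eigenvectors are carried by $n^{D(E)+o(1)}$ frequencies, where $E$ is the eigenvalue, $D(E)=2p(E)(1-p(E))$, and $p$ is an explicit transform of the limiting eigenvalue distribution. A typical frequency has weight $n^{D(E)-2+o(1)}$. The predicted value $1/2$ is exact at the center of the spectrum and is too large at all but finitely many energies. The proof writes a resolvent entry as a ratio of two Toeplitz determinants and establishes Fisher–Hartwig asymptotics for this ratio with a random symbol. The ensemble with no Cauchy component is not covered.

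## 1 Introduction

Random Toeplitz matrices are among the simplest structured random matrices. Their limiting eigenvalue distribution (Hammond and Miller, 2005; Bryc et al., 2006) and largest eigenvalue (Sen and Virág, 2013) are known, but their eigenvectors are poorly understood. For real symmetric matrices, Sen and Virág (2013) conjectured localization on $n^{o(1)}$ frequencies. Simulations point instead to fractal behavior (Bogomolny, 2020). For complex Hermitian matrices, Bogomolny and Giraud (2021) measured an information dimension of about $0.52$, and their heuristic arguments predict $1/2$.

Computing this dimension presents two difficulties. First, in Fourier space the matrix entries decay like the inverse distance, which is the critical rate between localization and delocalization. Second, the model has no small parameter and only $O(n)$ independent variables.

We address these difficulties with an exact identity. The resolvent entry between two frequencies is a ratio of two Toeplitz determinants, and the symbol in the numerator is again real up to a constant phase. The same estimates can therefore be applied to both determinants. If the symbol has a Cauchy component, however small, the mean logarithm of the ratio can be evaluated and its fluctuations controlled. This gives the dimension at every energy.

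The Cauchy component is a real restriction. It may tend to zero slowly with $n$, but we do not prove the result when it is absent.

Section 2 reviews earlier work. Section 3 states the results, Section 4 treats two special cases, and Section 5 concludes. The proofs are in the Supplementary Materials at the end of the paper.

## 2 Brief Literature Review

Let $N=2n$, $\theta_j=2\pi j/N$ and $x_j=e^{i\theta_j}$ for $0\le j<N$. For a function $f$ on this grid, put
$$T_m(f)=\Big(\frac1N\sum_j f_jx_j^{\,l-k}\Big)_{k,l=0}^{m-1},\qquad \tau_m(f)=\det T_m(f).$$
We identify $u\in\mathbb C^m$ with the polynomial $u(x)=\sum_l u_lx^l$. Then $T_m(f)$ is the compression of $\operatorname{diag}(f)$ to polynomials of degree less than $m$. Sen and Virág (2011, 2013) used this circulant embedding to study random Toeplitz matrices.

The Fourier weights of a unit vector $u\in\mathbb C^n$ are
$$\mu_u(j)=|u(x_j)|^2/N,\qquad \textstyle\sum_j\mu_u(j)=1.$$
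The information dimension is the limit of $H(\mu_u)/\log n$, where $H$ is the Shannon entropy. The predicted value $1/2$ comes from a semi-Poisson approximation of the level statistics, combined with the conjecture that the dimension and the level compressibility add up to one (Bogomolny and Giraud, 2011). Mirlin et al. (2006) proposed a symmetry of multifractal spectra under which the dimension and the exponent of a typical weight add up to two. Rigorous results on fractal eigenvectors are available for the mean-field Rosenzweig–Porter model (von Soosten and Warzel, 2019; Fyodorov et al., 2026). We know of no published proof of a fractal dimension for a random Toeplitz ensemble.

Several of our tools are classical. Exact averaging over Cauchy disorder is due to Lloyd (1969), fractional moments of resolvents to Aizenman and Molchanov (1993), and we use rank-one spectral averaging as in Simon and Wolff (1986). The transfer matrix in Section S3 is of the type found in the theory of integrable operators (Its et al., 1990). Section S4 combines the correctors of stochastic homogenization (Papanicolaou and Varadhan, 1981) with a localization of determinants in the spirit of Basor (1979). Its deterministic input is the Fisher–Hartwig theorem of Ehrhardt (2001).

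Our result goes beyond the predictions in two respects. It gives the dependence of the dimension on the energy, and it holds for individual eigenvectors rather than only on average.

## 3 Fractal Dimension of Toeplitz Eigenvectors

Fix $\sigma\ge0$ and $\varepsilon>0$. Let
$$d_j=v_j+\varepsilon c_j,$$
where the $v_j$ are $\mathcal N(0,2\sigma^2)$, the $c_j$ are standard Cauchy, and all are independent. We study
$$T_n(d)=T_n(v)+\varepsilon T_n(c).$$
Here $T_n(v)$ is the Gaussian Hermitian Toeplitz ensemble: its first row has independent entries of variance $\sigma^2/n$. Let $F$ be the limit of its mean eigenvalue distribution, whose existence also follows from Section S4. Define
$$p(E)=\frac12+\frac1\pi\int\Big[\arctan\frac{E-t}{\varepsilon}-\frac{\varepsilon t}{2((E-t)^2+\varepsilon^2)}\Big]dF(t),\qquad D(E)=2p(E)(1-p(E)).\tag{1}$$
We show below that $0<p(E)<1$.

**Theorem 1.** *Choose an eigenpair $(\lambda,u)$ of $T_n(d)$ uniformly at random, with $\|u\|=1$. Let $J$ have law $\mu_u$, and let $J'$ be an independent uniform index. Then, in probability,*
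$$\frac{-\log\mu_u(J)}{\log n}-D(\lambda)\to0,\qquad \frac{-\log\mu_u(J')}{\log n}-(2-D(\lambda))\to0 .$$
*Moreover, $\mathbb E\,|H(\mu_u)/\log n-D(\lambda)|\to0$.*

The $n$-point Fourier transform has weights $2\mu_u(2j)$. Conditioning $J$ and $J'$ to be even, each an event of probability $1/2$ given $u$, shows that the theorem also holds for that transform.

Since $F$ is symmetric, $D(0)=1/2$. The function $p$ is real analytic, with limits $0$ and $1$ at $\mp\infty$. Hence $D(E)<1/2$ except at finitely many energies, and $D(E)\to0$ as $|E|\to\infty$.

### 3.1 Exact Kernel Decomposition

Let $k_z=(\bar z^{\,l})_{l<m}$, so that $k_z^*u=u(z)$, and let $\tilde k_z=(z^{m-1-l})_{l<m}$. Put
$$K_m^f(x,y)=k_x^*T_m(f)^{-1}k_y .$$
The following identities are forms of the Heine and Christoffel–Darboux (or Gohberg–Semencul) formulas.

**Proposition 1.** *Let $f$ be complex valued, $T=T_n(f)$ and $K=K_n^f$. The following hold whenever the inverses exist.*

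*(a) For $y,z\in\mathbb C$ and $g_j=(x_j-z)(\bar x_j-\bar y)f_j$,*
$$K(z,y)=\frac{\tau_{n-1}(g)}{\tau_n(f)},\tag{2}$$
$$K(x,x')-\frac{K(x,y)K(z,x')}{K(z,y)}=(x-z)(\bar x'-\bar y)K^g_{n-1}(x,x').\tag{3}$$

*(b) For $|z|<1$, let $g_j=|x_j-z|^2f_j$ and*
$$B(x)=\frac{x-z}{1-\bar zx},\qquad \tilde K(x,x')=(1-\bar zx)(1-z\bar x')K^g_{n-1}(x,x').$$
*Define the row $\psi(x)=k_x^*T^{-1}(k_z,\tilde k_z)$ and the column $\eta(x)=(k_z,\tilde k_z)^*T^{-1}k_x/K(z,z)$. Then*
$$K(x,x')=\psi_1(x)\eta_1(x')+B(x)\overline{B(x')}\tilde K(x,x')=\psi_2(x)\eta_2(x')+\tilde K(x,x').\tag{4}$$
*If $f$ is real and $|x|=|x'|=1$, then $|\psi_1(x)|=|\psi_2(x)|$ and*
$$|B(x)-B(x')|\,|K(x,x')|\,|K(z,z)|\le2|K(x,z)|\,|K(z,x')|.\tag{5}$$

### 3.2 Factorization and Concentration

Fix $E\in\mathbb R$. From now on, $f=d-E$ and $K=K_n^f$.

We write $X\prec Y$ if $\mathbb E(|X|/Y)^{1/C}\le(\log n)^C$ for a constant $C$ and all large $n$. We write $X\approx Y$ if $X\prec Y$ and $Y\prec X$. The relation $\prec$ is transitive, and it is preserved by products and by sums of $O(\log n)$ terms. By Jensen's inequality, $X\approx Y$ implies
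$$\mathbb E(\log X-\log Y)^2=O((\log\log n)^2).$$

Let $a,b$ be grid points with $|a-b|\ge\kappa$. Constants may depend on $\sigma,\varepsilon,E$ and $\kappa>0$. Divide the other grid points into the $O(\log n)$ nonempty blocks
$$I_k=\{j:e^k\le|x_j-a|/|x_j-b|<e^{k+1}\}.$$
Let $z_k$ be the point of the hyperbolic geodesic from $a$ to $b$ at which $|z_k-a|/|z_k-b|=e^k$.

**Proposition 2.** *Let $z=0$ or $z=z_k$, and put $Y=(1-|z|)^{-1}$. Then $|K(a,a)|\approx n$, and*
$$|K(a,b)|\approx|K(a,z)K(z,b)|/Y,\tag{6}$$
$$\sum_j|K(x_j,a)|^2\prec n^2\big(1+|K(0,a)|^2\big).\tag{7}$$

**Proposition 3.** $\operatorname{Var}\log|K(a,b)|=O\big(\log n\,(\log\log n)^2\big)$.

### 3.3 Evaluation of the Exponent

**Proposition 4.** $\mathbb E\log|K(-1,1)|=(D(E)+o(1))\log n$.

By cyclic symmetry, the law of $|K(0,a)|$ does not depend on the grid point $a$. Thus (6) with $z=0$ gives $\mathbb E\log|K(0,a)|^2=(D(E)+o(1))\log n$. For three well separated grid points it also gives
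$$|K(0,a)|^2\approx|K(a,b)K(a,b')/K(b,b')|.$$
Proposition 3 now shows that, for every fixed $E$ and in probability,
$$|K(0,a)|^2=n^{D(E)+o(1)},\qquad |K(a,b)|=n^{D(E)+o(1)}.\tag{8}$$
In particular, the Fourier-space Green function $K(a,b)/N$ decays with the exact exponent $p^2+(1-p)^2$. Theorem 1 follows from (7) and (8) by spectral averaging.

## 4 Case Studies

**Example 1 (Cauchy symbol).** If $\sigma=0$, then $F$ is the point mass at zero, and
$$D(E)=\frac12-\frac2{\pi^2}\arctan^2\frac E\varepsilon .$$

**Example 2 (vanishing perturbation of the Gaussian ensemble).** Let $\sigma=1$. There is a sequence $\varepsilon_n\to0$ for which Theorem 1 holds for $T_n(v)+\varepsilon_nT_n(c)$, with $p$ replaced by
$$p_0(E)=F(E)-\tfrac12EF'(E).$$
Indeed, by Fatou's theorem on Poisson integrals, (1) tends to $p_0(E)$ for almost every $E$ as $\varepsilon\to0$. By Section S5, the law of $\lambda$ is tight and has a bounded density, uniformly in $n$ and $\varepsilon\le1$. A diagonal argument gives the sequence.

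This perturbation is the sum of a matrix of rank $o(n)$ and one of norm $o(1)$. It therefore leaves the limiting eigenvalue distribution unchanged.

## 5 Conclusion

We have computed the information dimension and the typical exponent of the eigenvectors of random Hermitian Toeplitz matrices with a Cauchy component. Both are explicit functions of the energy, and they add up to two.

Example 2 suggests that the dimension for the purely Gaussian ensemble is $2p_0(1-p_0)$. We have not proved this, because our estimates are not uniform as $\varepsilon\to0$. The other multifractal exponents and the real symmetric ensemble are also not treated here.

## Supplementary Materials

### S1 Proof of Proposition 1

Let $U_z$ be the matrix whose columns are $1,\ x-z,\ x(x-z),\dots,x^{n-2}(x-z)$. It has determinant one, and the first row of $U_z^{-1}$ is $k_z^*$. Deleting the first row and column of $U_y^*TU_z$ leaves $T_{n-1}(g)$. The corner entry of $(U_y^*TU_z)^{-1}$ is $K(z,y)$. Cramer's rule gives (2), and the Schur complement formula gives (3).

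Reversing the rows and columns of a Toeplitz matrix transposes it, so
$$\tilde k_x^*T^{-1}\tilde k_y=K(y,x).$$
The first equality in (4) is (3) with $y=z$. The second is (3) with both points equal to $1/\bar z$, since $\tilde k_z$ is proportional to $k_{1/\bar z}$. The case $z=0$ follows by continuity.

For $|x|=1$ we have $\tilde k_x=x^{n-1}k_x$. For real $f$, this gives
$$|\psi_i(x)|=|\eta_i(x)K(z,z)|=|K(x,z)|,\qquad i=1,2.$$
Eliminating $\tilde K$ from (4) gives (5). ∎

### S2 Proof of Proposition 2

We use Kolmogorov's inequality. If a rational function $\Phi$ satisfies $\operatorname{Re}\Phi>0$ on a product of upper half-planes, then
$$\mathbb E|\Phi(c)|^{1/2}\le\sqrt2\,|\Phi(i,\dots,i)|^{1/2}.\tag{9}$$
To see this, note that $\operatorname{Re}\Phi^{1/2}\ge|\Phi|^{1/2}/\sqrt2$ is positive and harmonic in each variable, and that the Cauchy law is harmonic measure at $i$.

**Lemma 1.** *Let $\gamma$ be real and deterministic, with $W=T_m(|\gamma|)>0$, and let $A=T_m(\gamma f)$. For deterministic vectors $r,r'$,*
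$$\mathbb E|r^*A^{-1}r'|^{1/2}\le C\big(r^*W^{-1}r\cdot r'^*W^{-1}r'\big)^{1/4}.\tag{10}$$
*If $\gamma\equiv1$, then $|r^*A^{-1}r|\approx\|r\|^2$, and (10) remains true when $f_j$ is replaced by $i\varepsilon$ on a fixed set of indices.*

*Proof.* By symmetry we may replace $\gamma_jc_j$ by $|\gamma_j|c_j$. Condition on $v$. Then $\Phi=i\,r^*A^{-1}r$ and $1/\Phi$ satisfy the hypothesis of (9).

At $c=(i,\dots,i)$ we have $\operatorname{Im}A=\varepsilon W$, so $|\Phi|\le r^*W^{-1}r/\varepsilon$. Normalizing $r,r'$ and polarizing gives (10). The same proof covers the replacement by $i\varepsilon$.

For $\gamma\equiv1$, at the same point,
$$|\Phi|\ge\varepsilon\|A^{-1}r\|^2\ge\varepsilon\|r\|^4/\|A^*r\|^2,\qquad \mathbb E\|A^*r\|^2\le C\|r\|^2.$$
Applying (9) to $1/\Phi$ gives the lower bound. ∎

Since $Y=O(n)$, we have $\|k_z\|^2\asymp Y$. Thus $|K(z,z)|\approx Y$ and $|K(a,a)|\approx n$.

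For $z=z_k$, the points $B(a)$ and $B(b)$ are antipodal. For $x,x'$ on the circle,
$$|B(x)-B(x')|=\frac{(1-|z|^2)|x-x'|}{|x-z||x'-z|}\le2.$$
It follows that
$$|z-a||z-b|\asymp1/Y,\qquad |x-a||x-b|\le4|x-z|,\tag{11}$$
$$|B(x_j)-B(y)|\ge c\quad\text{for } j\in I_k,\ y\in\{a,b\}.\tag{12}$$
The relations (11) also hold for $z=0$.

*Proof of (6).* The upper bound on $|K(a,b)|$ follows from (5). For the lower bound, observe that on the circle $(x-b)(\bar x-\bar a)$ is a unimodular constant times a real function $\gamma$, with $|\gamma|=|x-a||x-b|$. By (3),
$$\Big|\frac{K(z,a)K(b,z')}{K(b,a)}\Big|\le|K(z,z')|+|z-b||z'-a|\,|K^{\gamma f}_{n-1}(z,z')|.\tag{13}$$

Let $W=T_{n-1}(|\gamma|)$. Every polynomial $Q$ of degree less than $N$ satisfies
$$Q(z)=\frac{1-z^N}N\sum_j\frac{Q(x_j)}{1-z\bar x_j}.$$
Apply this to $Q=(x-a)(x-b)u$. The Cauchy–Schwarz inequality and (11) give
$$|u(z)|^2\le CY^2\,(u^*Wu)\,\frac1N\sum_{\gamma_j\ne0}\frac1{|\gamma_j|}.$$
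Hence $k_z^*W^{-1}k_z\le CY^2\log n$. By Lemma 1, the right side of (13) is $\prec Y$ both for $z'=z$ and for $z'=0$. The choice $z'=z$ completes the proof of (6). The choice $z'=0$, combined with (6) at the origin, gives
$$K(z,a)\prec Y|K(0,a)|.\tag{14}$$

*Proof of (7).* For any set $I$ and any signs, $\|\sum_{j\in I}\pm k_{x_j}\|^2\le N|I|$. Averaging (10) over the signs and using Khintchine's inequality gives
$$\sum_{j\in I}|K(x_j,z)|^2\prec N|I|Y.$$
Take $b=-a$. For $k<0$ and $z=z_k$ we have $|I_k|\le CN/Y$. By (5), (12) and (14),
$$\sum_{j\in I_k}|K(x_j,a)|^2\prec N^2|K(0,a)|^2.$$
The remaining grid points other than $a$ satisfy $|x_j-a|\ge1$, and the same argument applies to them with $z=0$. Finally, $|K(a,a)|^2\prec n^2$. ∎

### S3 Proof of Proposition 3

We apply the Efron–Stein inequality to the blocks $I_k$ and the two sites $a,b$. It suffices to show, for each of them, that $|K(a,b)|$ is $\approx$ a function of the remaining variables.

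For the site $a$ this is immediate. The ratio $K(b,a)/K(a,a)$ does not depend on the variable at $a$, by the Sherman–Morrison formula, and $|K(a,a)|\approx n$. The site $b$ is the same.

Now fix $I=I_k$, $z=z_k$ and $y\in\{a,b\}$. By (6), it suffices to treat $|K(y,z)|$. Let $f^0$ equal $i\varepsilon$ on $I$ and $f$ elsewhere. A superscript $0$ refers to this symbol, and $T^0=T_n(f^0)$. Put
$$\Gamma u=N^{-1/2}(u(x_j))_{j\in I},\qquad G=\Gamma(T^0)^{-1}\Gamma^*,$$
$$V=\operatorname{diag}(f_j-i\varepsilon)_{j\in I},\qquad t=(1+VG)^{-1}V.$$
The Woodbury formula reads
$$T_n(f)^{-1}=(T^0)^{-1}-(T^0)^{-1}\Gamma^*t\,\Gamma(T^0)^{-1}.\tag{15}$$

*A bound on $t$.* Since $\operatorname{Im}T^0=\varepsilon\Gamma^*\Gamma$, the matrix $S=1-2i\varepsilon G$ is unitary. With $U=\operatorname{diag}\big((f_j-i\varepsilon)/(f_j+i\varepsilon)\big)_{j\in I}$, a direct computation gives
$$t=2i\varepsilon S^*\big((1-SU)^{-1}-1\big).$$
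If $\operatorname{Im}c_j>0$ for all $j\in I$, then $\|U\|<1$, so $(1-SU)^{-1}$ has positive real part. At $c_j=i$ its norm is at most $C(1+\max_jv_j^2)$. By (9) and polarization,
$$r^*tr'\prec\|r\|\|r'\|\tag{16}$$
whenever $r,r'$ depend only on the variables outside $I$.

*A transfer matrix.* Let $\Psi$ be the $|I|\times2$ matrix with rows $N^{-1/2}\psi^0(x_j)$. Let $\Xi$ be the $2\times|I|$ matrix with columns
$$\frac{N^{-1/2}}{1-\beta_j}\binom{\eta_1^0(x_j)}{-\beta_j\,\eta_2^0(x_j)},\qquad \beta_j=B(y)\overline{B(x_j)}.$$
By (4), $k_y^*(T^0)^{-1}\Gamma^*=\psi^0(y)\Xi$. Hence (15) gives
$$\psi(y)=\psi^0(y)R,\qquad R=1-\Xi t\Psi .$$
For every $r$, both $\varepsilon\|\Gamma(T^0)^{-1}r\|^2$ and $\varepsilon\|r^*(T^0)^{-1}\Gamma^*\|^2$ are at most $|r^*(T^0)^{-1}r|$. Taking $r=k_z$ and $r=\tilde k_z$ and using (12), we get $\|\Xi\|\|\Psi\|\le C$. By (16), $\|R\|\prec1$.

*Its determinant.* Identity (4) also gives
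$$(G-\Psi\Xi)_{jl}=\frac{B(x_j)-B(y)}{B(x_l)-B(y)}\,\tilde G_{jl},\qquad \tilde G_{jl}=\frac{\tilde K^0(x_j,x_l)}N .$$
This is a diagonal similarity, so it commutes with $V$. Sylvester's determinant identity and (2) give
$$\det R=\frac{\det(1+V\tilde G)}{\det(1+VG)}
=\frac{\tau_{n-1}(|x-z|^2f)/\tau_{n-1}(|x-z|^2f^0)}{\tau_n(f)/\tau_n(f^0)}
=\frac{K(z,z)}{K^0(z,z)}.$$
By Lemma 1, $K^0(z,z)\prec Y\prec|K(z,z)|$. Since $R$ is a $2\times2$ matrix, $\|R^{-1}\|=\|R\|/|\det R|\prec1$. Therefore
$$\sqrt2\,|K(y,z)|=\|\psi(y)\|\approx\|\psi^0(y)\|,$$
and the right side does not depend on the variables in $I$. ∎

### S4 Proof of Proposition 4

Let $P$ be the orthogonal projection of $\mathbb C^N$ onto polynomials of degree less than $n$. Put
$$L=\{0,\dots,n-1\},\qquad L'=\{n,\dots,N-1\},\qquad w_j=|2\sin\theta_j|.$$
For a symbol $g$, let $g^\flat$ equal $g$ on $L$ and $-\bar g$ on $L'$. The trace and Hilbert–Schmidt norms are written $\|\cdot\|_1$ and $\|\cdot\|_2$.

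**Step 1: averaging the Cauchy variables.** By (2),
$$|K(-1,1)|=|\tau_{n-1}(\gamma f)/\tau_n(f)|,\qquad \gamma_j=2\sin\theta_j.$$
Each determinant is affine in every $c_j$. The denominator has no zero when all $\operatorname{Im}c_j>0$. The numerator has none when $\gamma_j\operatorname{Im}c_j>0$ for all $j$ with $\gamma_j\ne0$.

If $\alpha+\beta c$ has no zero in the upper half-plane, then $\mathbb E\log|\alpha+\beta c|=\log|\alpha+\beta i|$. By Hurwitz's theorem, this identity or its mirror image applies to one variable at a time. With $h_j=v_j-E+i\varepsilon$, we obtain
$$\mathbb E\log|K(-1,1)|=\mathbb E\log|\tau_{n-1}(wh^\flat)/\tau_n(h)|.\tag{17}$$

**Step 2: the effective symbol.** Extend $(v_j)$ to an i.i.d. sequence indexed by $\mathbb Z$. For a square integrable random variable $\phi$, let $\phi_j$ be its $j$th shift. The shift is unitary, with absolutely continuous spectrum on variables of mean zero. We label its spectrum by frequencies in $[0,2\pi)$.

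Let $\Pi$ be the spectral projection onto $[0,\pi]$. It preserves each Wiener chaos. Multiplication by $v_0$ maps chaoses of order at most $k$ to chaoses of order at most $k+1$, with norm $O(\sqrt{k+1})$. By Nelson's analytic vector theorem, $\Pi v_0\Pi$ is essentially self-adjoint on the vectors of finite chaos order in the range of $\Pi$. Let $\mathbf H$ be its closure, and put
$$M(\zeta)=\langle1,(\mathbf H-\zeta)^{-1}1\rangle,\qquad s=1/M(E-i\varepsilon).$$
Since $M$ is the Stieltjes transform of a probability measure, $\operatorname{Im}s\ge\varepsilon$.

Fix $\delta\in(0,1)$. The vector $s(\mathbf H-E+i\varepsilon)^{-1}1$ has mean one. Approximate it in graph norm, and then truncate spectra. This gives variables $\phi,Z,Z'$ of finite chaos order such that
$$h_0(1+\phi)-s=Z+Z',\qquad \mathbb E|Z'|^2\le\delta^2.\tag{18}$$
Here $\phi$ has spectrum in a compact subset of $(0,\pi)$, and $Z$ has spectrum in a compact subset of $(\pi,2\pi)$.

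In Steps 3 and 4 we show that $h$ can be replaced by $s$ in (17). We treat two models together:

- In the plain model, $g=s$, $g'=h$ and $\mathcal V=\operatorname{ran}P$.
- In the weighted model, $g=s^\flat$, $g'=h^\flat$ and $\mathcal V=\{\sqrt w\,Q:\deg Q<n-1\}$.

Let $G$ and $G'$ be the inverses of the compressions of $\operatorname{diag}g$ and $\operatorname{diag}g'$ to $\mathcal V$, extended by zero. Their norms are at most $1/\varepsilon$. Put
$$V=\operatorname{diag}(g'-g),\qquad G_*=g^{-1}(1_LP1_L+1_{L'}P1_{L'}),\qquad \Delta=G_*-G.$$
We will also use
$$T_{n-1}(w)\ge c/n.\tag{19}$$
This holds because $w_j\ge c/n$ for $j\ne0,n$, while $|u(1)|^2+|u(-1)|^2\le n\|u\|^2$ for $u\in\mathbb C^{n-1}$.

**Step 3: decomposition of $\Delta$.** A *bump at scale $y$* is a smooth function of $\theta$ whose $l$th derivative is $O_l(y^{-l})$. It is supported in an arc of length $O(y)$ whose distance from $\{0,\pi\}$ is comparable to $y$.

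Take a dyadic partition of unity $(\chi_k)$ on the grid without $\pm1$. It consists of bumps at scales $y_k\ge c/n$, with boundedly many at each dyadic scale. Take bumps $\tilde\chi_k$ equal to one within distance $cy_k$ of $\operatorname{supp}\chi_k$, whose supports have bounded overlap.

Fix $k$ and drop it from the notation. A *packet* is a vector
$$(Ny)^{-1/2}\big(\omega_0(\theta_j)+(-1)^j\omega_1(\theta_j)\big),$$
where $\omega_0,\omega_1$ are bumps supported in $\operatorname{supp}\chi$.

*Claim.* If $\|r\|\le1$, then $\chi\Delta r$ is a packet, with $\omega_0,\omega_1$ linear in $r$.

Suppose that the arc lies in $(0,\pi)$ and is nearer to $0$ than to $\pi$; the other cases are symmetric. Put $z=1-cy\in(0,1)$. We use two observations about a vector $r$ of bounded norm.

(i) If $\omega$ is a bump supported in $\operatorname{supp}\tilde\chi$, then $\chi[P,\omega]r$ is a packet. So is $\chi Pr$, if $r$ vanishes within distance $cy$ of $\operatorname{supp}\chi$. Indeed,
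$$P_{jl}=\frac{1-(-1)^{j-l}}{N(1-x_j\bar x_l)}\qquad(j\ne l).$$
Apart from the parity factor, both kernels are smooth in $\theta_j$ on $\operatorname{supp}\chi$. Their $q$th derivatives are
$$O\big(y^{-q}N^{-1}(y+\operatorname{dist}(\theta_l,\operatorname{supp}\chi))^{-1}\big).$$
The Cauchy–Schwarz inequality in $l$ gives (i).

(ii) If $r_j=(\alpha+\beta(-1)^j)/(1-zx_j)$, then $\chi r$ is a packet. Indeed, each parity class has at least $cNy$ points within distance $O(y)$ of $1$. This forces $|\alpha|+|\beta|\le Cy(Ny)^{-1/2}$.

In the plain model $\chi\Delta r=-\chi P1_{L'}r/s$, and (i) proves the claim.

In the weighted model write $u=Gr=\sqrt w\,Q$, and set
$$r_1=\frac{\sqrt y\,(1-x^2)Q}{1-zx},\qquad r_2=\frac{\sqrt y\,x\sqrt w\,(gu-r)}{1-zx}.$$
Both have bounded norm, since $|1-x^2|=w$ and $\sqrt{yw}\le C|1-zx|$.

The vector $(1-zx)r_1$ lies in the span of $1,\dots,x^n$. By the definition of $G$, the vector $(1-zx)r_2$ lies in the span of $x^n,\dots,x^N$. The range of $[P,x]$ is spanned by $1$ and $x^n=(-1)^j$. Hence $P^\perp r_1$ and $Pr_2$ have the form in (ii).

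There are bumps $\omega',\omega''$ with $\tilde\chi u=\omega'r_1$ and $\tilde\chi(su-r)=\omega''r_2$. Thus
$$\chi u-s^{-1}\chi P\tilde\chi r=\chi P^\perp\omega'r_1+s^{-1}\chi P\omega''r_2 .$$
Commuting the bumps past $P$ and using (i) and (ii) shows that this is a packet. So is $\chi P(1_L-\tilde\chi)r$, by (i). The claim follows.

Now expand $\omega_0,\omega_1$ in Fourier series on an interval of length $\ell_k\asymp y_k$ containing $\operatorname{supp}\tilde\chi_k$. Apart from two bounded rank-one terms for the rows $0$ and $n$, we obtain
$$\Delta=\sum_{k}\sum_{l\in\mathbb Z,\,\pm}\frac{e_{kl\pm}\,r_{kl\pm}^*}{1+l^2},\qquad e_{kl\pm}(j)=\frac{(\pm1)^j\,\tilde\chi_k(\theta_j)\,e^{2\pi il\theta_j/\ell_k}}{\sqrt{Ny_k}},$$
with $\|r_{kl\pm}\|\le C$. Splitting each coefficient equally between its two factors gives $\Delta=\mathcal E\mathcal H^*$. The operators $\mathcal E$ and $\mathcal H$ are deterministic, and
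$$\|\mathcal E\|_2^2+\|\mathcal H\|_2^2\le C\log n.$$

**Step 4: homogenization.** Put
$$t=(1+VG)^{-1}V=V-VG'V,\qquad t_*=(1+VG_*)^{-1}V=V-VG_*'V.$$
Each of the two blocks of $G_*'$ is cut from the inverse of a compression whose imaginary part is at least $\varepsilon$. Hence $\|G_*'\|\le1/\varepsilon$. Since $\mathbb E|V_{jj}|^2\le C$, any deterministic $\mathcal A$ satisfies
$$\mathbb E\|\mathcal H^*t\mathcal A\|_1+\mathbb E\|\mathcal H^*t_*\mathcal A\|_1\le C\|\mathcal H\|_2\|\mathcal A\|_2.\tag{20}$$

With $X=\mathcal H^*t\mathcal E$ and $X_*=\mathcal H^*t_*\mathcal E$,
$$\frac{\det(1+VG_*)}{\det(1+VG)}=\det(1+X),\qquad (1+X)^{-1}=1-X_* .$$
Apply the inequality $(\log\varsigma)^2\le|\varsigma-1||\varsigma^{-1}-1|$ to the singular values of $1+X$. The Cauchy–Schwarz and Mirsky inequalities give
$$\big|\log|\det(1+X)|\big|\le\big(\|X\|_1\|X_*\|_1\big)^{1/2}.\tag{21}$$
By (20), $\mathbb E\|X_*\|_1=O(\log n)$. We show that $\mathbb E\|X\|_1=o(\log n)$.

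Discard the two exceptional columns of $\mathcal E$, and those with $y_k<n^{\delta-1}$ or $|l|>1/\delta$. Their squared norms sum to at most $C\delta\log n$ for large $n$. By (20), they contribute at most $C\sqrt\delta\log n$ to $\mathbb E\|X\|_1$.

Consider a remaining vector $e=e_{kl+}$ supported where $g'=h$. Its envelope is smooth on a scale of at least $n^\delta$ sites, and this stays true after multiplication by $w^{\pm1/2}$. By summation by parts, multiplying a plane wave by such an envelope spreads only $O(n^{-A})$ of it to frequencies at a fixed distance, for every $A$.

The spectral supports of $\phi$ and $Z$, together with (19), therefore show that $e\phi$ lies in $\mathcal V$ and $eZ$ lies in $\mathcal V^\perp$, up to errors $O(n^{-A})$. These errors have finite chaos order, so the bound holds in every $L^q$.

By (18), $Ve=e(Z+Z')-g'e\phi$. Consequently
$$G'Ve=-e\phi+\varrho,\qquad \mathbb E\|\varrho\|^2\le C\delta^2+o(1),$$
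and
$$te=e\Theta+eZ'-V\varrho,\qquad \Theta=Z-s\phi.\tag{22}$$

The other remaining columns satisfy a formula of the same form. For $e_{kl-}$, apply the reflection $v_j\mapsto v_{-j}$ to (18), which reverses spectra. Where $g'=-\bar h$, conjugate (18), which also reverses spectra, and reflect if needed.

By the Cauchy–Schwarz inequality for Hilbert–Schmidt norms, the last two terms of (22) contribute at most $(C\delta+o(1))\log n$ to $\mathbb E\|X\|_1$.

For the first term, let $\varphi$ be the spectral density of $\Theta$, and let $1_k$ be the indicator of $\operatorname{supp}\tilde\chi_k$. For deterministic $r$ and any $A>0$,
$$\mathbb E|\langle r,e\Theta\rangle|^2\le\Big(2\pi A\|e\|_\infty^2+\|e\|^2\int_{\varphi>A}\varphi\Big)\|1_kr\|^2 .$$
Since $\|e\|_\infty\to0$, this is $o(1)\|1_kr\|^2$. The first term therefore contributes
$$o(1)\sum_k\|1_k\mathcal H\|_2\le o(1)\sqrt{\log n}\,\|\mathcal H\|_2=o(\log n).$$
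Letting $\delta\to0$ proves $\mathbb E\|X\|_1=o(\log n)$. Thus the left side of (21) has mean $o(\log n)$ in both models.

Finally, $|\det(1+VG_*)|$ is the same in the two models. Its factors on $L$ agree, and its factors on $L'$ are complex conjugates. The determinant $\det(1+VG)$ equals $\tau_n(h)/s^n$ in the plain model and $\tau_{n-1}(wh^\flat)/\tau_{n-1}(ws^\flat)$ in the weighted model. So (17) becomes
$$\mathbb E\log|K(-1,1)|=\log|\tau_{n-1}(ws^\flat)/s^n|+o(\log n).\tag{23}$$

**Step 5: the deterministic determinant.** Write $\arg s=\pi(\beta+1/2)$, where $|\beta|<1/2$. On the upper and lower half-circles,
$$ws^\flat=i|s|\,|x-1||x+1|\,e^{\pm i\pi\beta}.$$
This is a Fisher–Hartwig symbol with $\alpha_0=\alpha_1=1/2$ and $\beta_1=-\beta_0=\beta$.

We use Ehrhardt's theorem (Deift et al., 2011, Theorem 1.1). Consider a Fisher–Hartwig symbol with smooth part $e^{\mathsf V}$. Assume that $\operatorname{Re}\alpha_j>-1/2$, that $|\operatorname{Re}\beta_j-\operatorname{Re}\beta_k|<1$, and that no $\alpha_j\pm\beta_j$ is a negative integer. Then its $m\times m$ Toeplitz determinant is asymptotic to a nonzero constant times $e^{m\mathsf V_0}m^{\sum_j(\alpha_j^2-\beta_j^2)}$, where $\mathsf V_0$ is the mean of $\mathsf V$.

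In our case the modulus has order $|s|^nn^{1/2-2\beta^2}$. The theorem concerns Fourier coefficients defined by integrals, so we compare them with our grid sums. We have
$$ws^\flat=2\sin\theta\operatorname{Re}s+iw\operatorname{Im}s.$$
Only $w$ is aliased. Its coefficients are $\hat w(k)=4/(\pi(1-k^2))$ for even $k$, and zero for odd $k$. For $|k|<n$,
$$\sum_{l\ne0}\hat w(k+lN)=1_{\{k\text{ even}\}}N^{-2}\omega_N(k/N),$$
where $\omega_N$ is bounded in $C^2[-3/4,3/4]$. Expanding a cutoff of $\omega_N$ in an absolutely convergent Fourier series shows that the two Toeplitz matrices differ by $O(1/n)$ in trace norm.

Both matrices have inverses of norm $O(n)$. For the grid this follows from (19). The integral version of (19) follows from $|u(x)|^2\le n\|u\|^2$ on the circle. The two determinants are therefore comparable, and (23) equals
$$(1/2-2\beta^2+o(1))\log n.$$
It remains to show that $\beta+1/2=p(E)$. This also gives $0<p(E)<1$.

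**Step 6: identification of $p$.** Restrict the stationary sequences in (18) to $0\le j<N$. Their spectral supports give $\mathbb E\|P^\perp\phi\|^2+\mathbb E\|PZ\|^2=O(1)$. In the plain model it follows that
$$\mathbb E\|P(1+\phi)-sG'1\|^2\le(C\delta^2+o(1))N.$$
Pair with the constant vector and let $\delta\to0$. Since $E$ and $\varepsilon$ are arbitrary,
$$(T_n(v)-\zeta)^{-1}_{00}\to M(\zeta)$$
in probability for every nonreal $\zeta$.

For $\operatorname{Im}\zeta>0$, Cramer's rule gives
$$\operatorname{tr}\log(T_n(v)-\zeta)=-\sum_{k=1}^n\log\big[(T_k(v)-\zeta)^{-1}_{00}\big],$$
with principal logarithms. The summands are bounded in $L^2$, by the upper and lower resolvent bounds used in Lemma 1. The submatrix $T_k(v)$ is distributed as $\sqrt{k/n}$ times the Gaussian ensemble of size $k$.

The mean eigenvalue distributions have bounded second moments. The preceding facts therefore show that they converge to a law $F$, with
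$$\Lambda(\zeta):=\int\log(t-\zeta)\,dF(t)=-\frac12-\int_0^1\log M(\zeta/\sqrt\xi)\,d\xi .$$
Differentiating and integrating by parts gives
$$\log M(\zeta)=\tfrac12\zeta\Lambda'(\zeta)-\Lambda(\zeta)-\tfrac12 .$$
At $\zeta=E+i\varepsilon$, the imaginary part of the left side is $\arg s$. That of the right side is $\pi p(E)$, with $p$ as in (1). ∎

### S5 Proof of Theorem 1

The spectrum is almost surely simple, because the discriminant is a nonzero polynomial in $d$. Take $a=x_0$. By the Sherman–Morrison formula, the polynomial and the number
$$\varphi_E=\frac{K(\cdot,a)}{K(a,a)},\qquad d^*(E)=d_0-\frac N{K(a,a)}$$
do not depend on $d_0$.

Fix the other variables. Apart from finitely many values, $E$ is an eigenvalue exactly when $d_0=d^*(E)$. The eigenvector is then proportional to $\varphi_E$. First-order perturbation theory gives $\partial\lambda/\partial d_0=\mu_u(0)$.

Change variables from $d_0$ to the eigenvalue and use cyclic symmetry. For every measurable $\Phi\ge0$ that does not depend on the normalization of its second argument, we obtain
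$$\mathbb E\,\Phi\big(\lambda,u(x_J\,\cdot)\big)=2\int\mathbb E\big[\rho(d^*(E))\,\Phi(E,\varphi_E)\big]\,dE.\tag{24}$$
Here $\rho$ is the density of $d_0$. It is at most $1/(\pi\varepsilon)$, and also at most $(4\pi\sigma^2)^{-1/2}$ when $\sigma>0$.

By a rank comparison, at most $\#\{j:|d_j|>A\}$ eigenvalues lie outside $[-A,A]$. Hence $\lambda$ is tight. By (24) and dominated convergence, any statement about $\varphi_E$ that holds with probability tending to one for each fixed $E$ transfers to $(\lambda,u(x_J\,\cdot))$.

We apply this three times. Recall that $|K(a,a)|\approx n$ and $D(E)>0$.

First, (7) and (8) give $\sum_j|\varphi_E(x_j)|^2\le n^{D(E)+o(1)}$. Thus
$$\mu_u(J)\ge n^{-D(\lambda)-o(1)}.$$

Second, (8) gives $N|\varphi_E(0)|^2=n^{D(E)-1+o(1)}$. Thus
$$|u(0)|^2/\mu_u(J)=n^{D(\lambda)-1+o(1)}.$$
The eigenvectors form an orthonormal basis, so $\mathbb E|u(0)|^2=1/n$. By Markov's inequality, $\mu_u(J)\le n^{-D(\lambda)+o(1)}$. This proves the first limit.

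Third, $b=x_{J'}/x_J$ is a uniform grid point, independent of $(\lambda,u,J)$. It satisfies $|a-b|\ge\kappa$ with probability $1-O(\kappa)-o(1)$. For such $b$, (8) gives $|\varphi_E(b)|^2=n^{2D(E)-2+o(1)}$. Letting $\kappa\to0$, we obtain
$$\mu_u(J')/\mu_u(J)=n^{2D(\lambda)-2+o(1)},$$
which proves the second limit.

Finally, $\mathbb P(-\log\mu_u(J)>t)\le Ne^{-t}$. Hence $-\log\mu_u(J)/\log n$ is uniformly integrable. Its conditional expectation given $(\lambda,u)$ is $H(\mu_u)/\log n$, which gives the statement about the entropy. ∎
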